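\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\newcommand{\ind}[1]{\mathrel{\downarrow^{\mathrm a}_{#1}}}
\newcommand{\U}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\R}{\mathbb R}
\newcommand{\claim}[1]{\medskip\noindent\underline{Claim #1}:}
\newcommand{\pf}{\smallskip\noindent\emph{Proof}: }

\title{NIP homogeneous structures: removing the rank hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every NIP structure homogeneous in a finite relational language is finitely bounded. Hence there are only countably many such structures. This was conjectured by Simon and was known for rosy structures. We also show that the theory of such a structure is quasi-finitely axiomatizable, and that it is finitely axiomatizable if and only if it is distal, if and only if it interprets no strongly minimal set. These results come from a description of types over finite sets: each one is determined by a bounded number of its parameters together with algebraic independence.
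\end{abstract}

\section{Introduction}

Henson \cite{Hen} showed that there are continuum many homogeneous directed graphs, so homogeneity in a finite language is far from enough for a classification. Stability changes the picture. Lachlan \cite{Lac} described the stable homogeneous structures, and there are countably many of them. Cherlin, Harrington and Lachlan \cite{CHL} proved that $\omega$-stable $\omega$-categorical theories are never finitely axiomatizable. Ahlbrandt and Ziegler \cite{AZ} and Hrushovski \cite{Hru} then showed that a finite axiomatization lacks only the assertion that certain sets are infinite. This paper proves results of this kind for homogeneous structures under the much weaker hypothesis NIP.

Call a structure \emph{finitely homogeneous} if it is homogeneous in a finite relational language. Such a structure is NIP exactly when the number of 1-types over a finite set $A$ is bounded by a polynomial in $|A|$. Simon \cite{Rank1} conjectured that there are only countably many of them, and made four finer predictions in \cite[Conjecture 8.1]{Rank1}. His main theorem concerns primitive $\omega$-categorical NIP structures of rank 1. There are finitely many of these with a given number of 4-types, and the unstable ones are finitely homogenizable, distal and finitely axiomatizable.

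Onshuus and Simon \cite{OS} went on to treat finitely homogeneous NIP structures that are \emph{rosy}. They showed that these have finite rank and admit distal, finitely axiomatizable expansions, so that there are countably many. To our knowledge this is the best previous result. Rosiness excludes trees, and without it the rank on which both papers rely is not available.

Here we assume nothing about rank or primitivity. We prove the countability conjecture, and parts (3) and (4) of \cite[Conjecture 8.1]{Rank1}. We do not obtain an explicit list of the structures, and parts (1) and (2) remain open; see Section \ref{sec:open}.

\subsection{Summary of results}

Our hypothesis is:

\smallskip
$(\star)$ $M$ is countably infinite, NIP, and homogeneous in a finite relational language $L$.

\begin{ex}
Up to inter-definability, the following structures satisfy $(\star)$. None of them is rosy.
\begin{itemize}
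\item The leaves of a dense tree, with finite or infinite branching, equipped with the $C$-relation or the $D$-relation.
\item The universal homogeneous ultrametric space with rational distances, equipped with the relation $d(x,y)\le d(z,w)$.
\item The limit of $D$-relations studied in \cite{ABM}.
\end{itemize}
\end{ex}

A structure $M$ is \emph{finitely bounded} if there is $k$ such that a finite $L$-structure embeds in $M$ as soon as all its substructures of size at most $k$ do.

\begin{thm}\label{th:bounded}
Every structure satisfying $(\star)$ is finitely bounded. In particular, up to isomorphism and renaming of symbols, there are only countably many such structures.
\end{thm}

Henson's graphs show that NIP cannot be omitted. Nor can finite homogeneity be weakened to $\omega$-categoricity, since there are continuum many stable $\omega$-categorical graphs with distinct ages \cite{BBHS}.

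Trees show that the number of 4-types no longer leaves finitely many possibilities \cite[Section 8]{Rank1}. There is still a finiteness theorem, in the style of Lachlan's. Let $\mathcal H(L,d)$ be the class of finite or countable homogeneous $L$-structures in which no atomic formula $\phi(x;y)$ with $|x|=1$ shatters a set of $d$ elements. Each structure satisfying $(\star)$ lies in one of these classes.

\begin{thm}\label{th:finite}
For each $L$ and $d$, there are finitely many members of $\mathcal H(L,d)$ such that every member of $\mathcal H(L,d)$ embeds in one of them.
\end{thm}

\begin{thm}\label{th:list}
Let $M$ satisfy $(\star)$.
\begin{enumerate}
\item For each $n$ there is $k$ with the following property. For any finite $A\subset M$ and $b\in M^n$, there is $D\subseteq A$ of size at most $k$ such that $\tp(b/A)$ is the unique extension of $\tp(b/D)$ to $A$ whose realizations $b'$ satisfy $\acl^{eq}(Db')\cap\acl^{eq}(A)=\acl^{eq}(D)$.
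\item The theory of $M$ is quasi-finitely axiomatizable.
\item The following are equivalent:
\begin{enumerate}
\item $M$ is distal;
\item the theory of $M$ is finitely axiomatizable;
\item no strongly minimal set is definable, with parameters, in $M^{eq}$.
\end{enumerate}
\end{enumerate}
\end{thm}

To illustrate statement 1, take a dense order with an equivalence relation $E$ having infinitely many classes, all dense. If the class of $b$ misses $A$, then no bounded part of $A$ isolates $\tp(b/A)$. But that type is determined by the two neighbours of $b$ in $A$ and the fact that $b/E$ is not algebraic over $A$.

Statement 1 is proved in Section \ref{sec:types}, and the other results in Section \ref{sec:main}. The implication (a)$\Rightarrow$(b) is due to Simon \cite[Theorem 8.3]{Rank1}. Statement 2 is part (3) of his conjecture, with no need to pass to a bi-interpretable structure. The implication (b)$\Rightarrow$(a) is part (4).

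\subsection{Overview of the proof}

In a distal theory, two tuples that can be inserted at different places in an indiscernible sequence can be inserted together. In general this fails. Simon \cite{Distal} showed that the failure behaves like a dependence relation of bounded weight, and Section \ref{sec:seq} works in his framework. We show there that under $(\star)$ this dependence is detected on pairs and is definable. The first proof uses a doubling argument of the kind found in the study of trivial stable theories \cite{Goode}.

Section \ref{sec:alg} is the core of the paper. It shows that dependence is always caused by a common imaginary, as in the example above, where two dependent points lie in the same $E$-class.

In Section \ref{sec:types} we transfer this to finite sets by compactness and the $(p,q)$-theorem, following the method of Chernikov and Simon \cite{CS}. The outcome is close in spirit to Simon's decomposition of a type into a generically stable part and a compressible part \cite{Decomp}. We do not use that theorem, and in our setting the first part becomes plain algebraic independence. We run the argument on an arbitrary $L$-structure whose small substructures embed in $M$. Since algebraically independent extensions always exist, the whole structure then embeds, which gives Theorem \ref{th:bounded}.

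\section{Preliminaries}

\subsection{Model theoretic terminology}

Throughout, $M$ satisfies $(\star)$, $T$ is its theory, $\U$ is a monster model, and $r\ge2$ bounds the arities in $L$. The theory $T$ is $\omega$-categorical and eliminates quantifiers. So the type of a tuple is determined by the types of its subtuples of length at most $r$.

Tuples are finite. Tuples and finite sets of parameters come from the home sort unless stated otherwise, but $\acl$ and $\dcl$ are always computed in $\U^{eq}$. If $\Sigma$ is a finite set of sorts of $M^{eq}$, then $\acl_\Sigma(A)$ is the part of $\acl(A)$ in those sorts. By $\omega$-categoricity, the size of $\acl_\Sigma(a)$ is bounded in terms of $\Sigma$ and $|a|$, and the relations $u\in\acl_\Sigma(x)$ and $x\equiv y$ are $0$-definable.

For subsets of $\U^{eq}$, write $A\ind C B$ if $\acl(AC)\cap\acl(BC)=\acl(C)$.

\begin{fact}[see {\cite[Section 1]{Adler}}]\label{fact:alg}\leavevmode
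\begin{enumerate}
\item If $A\ind C B$ and $A\ind{CB}B'$, then $A\ind C BB'$.
\item For all $A,B,C$ there is $A'\equiv_C A$ with $A'\ind C B$.
\item If $a\ind C b$, then there are realizations $a_0,a_1,\dots$ of $\tp(a/Cb)$ with $a_i\ind C a_j$ for all $i\ne j$.
\end{enumerate}
\end{fact}

Point 2 is a form of Neumann's lemma. For point 3, choose $a_j\ind{Cb}a_{<j}$ and apply point 1.

\subsection{Homogeneous structures}

The \emph{age} of $M$ is the class of finite structures that embed in it. It determines $M$, and a countable structure whose age is contained in it embeds in $M$. For each $n$ there is an \emph{extension axiom} $\varepsilon_n\in T$, which holds in a substructure $N\subseteq M$ exactly when $N$ realizes every 1-type over every subset of $N$ of size at most $n$. These axioms and the universal part of $T$ axiomatize $T$.

Let $E'\subseteq E$ be $0$-definable equivalence relations on the same $0$-definable set of tuples. The associated \emph{scheme of infinity} says, for each $m$, that every $E$-class contains at least $m$ $E'$-classes. In other words, it says that the fibers of a certain $0$-definable map in $M^{eq}$ are infinite. A theory is \emph{quasi-finitely axiomatizable} if it is axiomatized by one sentence and finitely many schemes of infinity.

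\subsection{NIP and distality}

We use two results on set systems. Sets $X_1,\dots,X_Q$ are \emph{Boolean independent} if all $2^Q$ intersections of the sets and their complements are non-empty.

\begin{fact}[$(p,q)$-theorem, \cite{Mat}; see {\cite[Chapter 6]{Guide}}]\label{fact:pq}
For each $Q$ there is $N$ such that the following holds. Let $\mathcal F$ be a family of subsets of a finite set with no $Q$ Boolean independent members. If any $Q$ or fewer members have a common point, then some set of at most $N$ points meets every member.
\end{fact}

\begin{fact}[\cite{CCT}; see also \cite{BKS}]\label{fact:cct}
For each $d$ there is $\kappa$ such that the following holds. Every non-empty family of subsets of a finite set, of VC-dimension at most $d$, has a member that is distinguished from all the others by its trace on some set of at most $\kappa$ points.
\end{fact}

The theory $T$ is \emph{distal} if, whenever two tuples can each be inserted in a dense indiscernible sequence, at distinct Dedekind cuts, they can be inserted simultaneously \cite{Distal}. By \cite{CS}, this agrees with the definition used in \cite{Rank1}.

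\begin{fact}[{\cite[Theorem 8.3]{Rank1}}]\label{fact:distal}
A distal finitely homogeneous structure is finitely axiomatizable.
\end{fact}

\section{Indiscernible sequences}\label{sec:seq}

\subsection{Breaks and fillers}

A \emph{line} is an indiscernible sequence $I=(a_i)_{i\in\I}$ of tuples, indexed by a countable dense set $\I\subset\R$. A finite set $Z\subset\R$ \emph{controls} a tuple $b$ if $\tp(a_{i_1},\dots,a_{i_n}/b)$ depends only on the order type of $(i_1,\dots,i_n)$ over $Z$.

By shrinking of indiscernibles (see \cite[Section 1.1]{Decomp}) and quantifier elimination, $b$ is controlled by a set of size at most $\beta$. Here $\beta$ depends only on $T$ and on the lengths of $b$ and the $a_i$. If $Z$ and $Z'$ control $b$, then so does $Z\cap Z'$: move one index at a time, across intervals that miss $Z$ or miss $Z'$. So there is a least controlling set $Z(b)=Z_I(b)$. Its elements are the \emph{breaks} of $b$. This set can only grow when $b$ or $I$ is enlarged.

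Let $\alpha$ be an increasing bijection of $\R$ that preserves $\I$ and fixes $Z(b)$ pointwise. Then $a_i\mapsto a_{\alpha(i)}$ extends to an automorphism fixing $b$. We call such an automorphism a \emph{slide over $b$}. It moves the breaks of any other tuple according to $\alpha$. More generally, suppose that $b$ has the same breaks in a larger line $I'$. Then an increasing bijection that fixes $Z(b)$ and maps $\I$ onto the index set of $I'$ gives an automorphism over $b$ taking $I$ onto $I'$. All the bijections we need exist by Cantor's back-and-forth argument.

\begin{defi}
A \emph{filler} is a tuple $f$, given with a \emph{position} $t\in\R\setminus\I$, such that inserting $f$ at $t$ yields a line. A finite family $F$ of fillers is \emph{compatible} if its positions are distinct and inserting all its members yields a line, denoted $IF$.

The family $F$ is \emph{free from} $b$ if it is compatible, none of its positions is in $Z(b)$, and $Z_{IF}(b)=Z(b)$. A filler \emph{meets} $b$ if its position is not in $Z(b)$ and it is not free from $b$.
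\end{defi}

We also regard a family of fillers as a tuple.

\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}
\item Fix distinct positions outside $Z(b)$. The families at those positions that are free from $b$ are the realizations of one complete type over $Ib$, the \emph{limit type}. Freeness passes to subfamilies and to subtuples of $b$.
\item If $F$ is compatible and none of its positions is in $Z_{IF}(b)$, then $F$ is free from $b$.
\item If $F$ and $F'$ are compatible families with disjoint sets of positions, then $F\cup F'$ is compatible if and only if $F$ is free from $F'$.
\item If $F_1,\dots,F_n$ are disjoint and their union is compatible, then all but at most $\beta$ of them are free from $b$.
\item If $g$ is free from $bc$ and $b\ind I c$, then $b\ind{Ig}c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The limit type consists of the formulas that hold of all terms of $I$ with indices close enough to the given positions. Point 1 is then immediate. In point 2, replacing the members of $F$ by nearby terms of $I$ does not change their type over $b$ and a given finite part of $I$, so $F$ realizes the limit type. Point 3 follows from points 1 and 2, because the positions of $F'$ control $F'$ in any line obtained by deleting $F'$ from a line containing it. For point 4, apply point 2 to each $F_j$ that has no position among the breaks of $b$ in $IF_1\dots F_n$. For point 5, there is an automorphism over $bc$ taking $I$ onto $Ig$.
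\end{proof}

The next lemma is a version of the strong base change lemma of \cite{Distal} and of its extension by Walker \cite{Walker}. The proof is the same alternation argument.

\begin{lemma}\label{lem:base}
Let $G$ be a finite set of fillers, not necessarily compatible, with positions outside $Z(bc)$. There is $G'\equiv_{Ib}G$ such that, whenever $G_0\subseteq G$ is free from $b$, the corresponding subset $G_0'$ is free from $bc$.
\end{lemma}
\begin{proof}
Suppose not. By compactness there is a finite $D\subset I$ with the following property: for every $G'\equiv_{Db}G$, there is $G_0$ free from $b$ such that $G_0'$ fails to realize the limit type over $Dbc$. Choose disjoint open intervals $O_t$ around the positions $t$ of $G$, missing $Z(bc)$ and the indices of $D$. We build lines $I=I_0\subset I_1\subset\cdots$ by inserting finitely many terms at a time inside these intervals, keeping $Z_{I_k}(b)=Z(b)$.

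Given $I_k$, take an automorphism over $b$ from $I$ onto $I_k$ whose bijection $\alpha$ is the identity outside the $O_t$, and satisfies $\alpha(t)\notin Z_{I_k}(bc)$ for each $t$. It fixes $D$. Let $G'$ be the image of $G$, and let $G'_0$ be as above. This family is free from $b$ with respect to $I_k$. Put $I_{k+1}=I_kG_0'$.

Terms of $I$ taken from the intervals $O_t$ do realize the limit type over $Dbc$. Since $G_0'$ does not, one of its positions is a break of $bc$ in $I_{k+1}$. So $bc$ gains a break at every step, which contradicts the bound on the number of breaks.
\end{proof}

\subsection{Triviality}

\begin{prop}\label{prop:trivial}
A compatible family whose members are each free from $b$ is free from $b$. A family of pairwise compatible fillers is compatible.
\end{prop}
\begin{proof}
The second statement follows from the first by induction and Lemma \ref{lem:basic}(3).

Call a compatible family \emph{critical for} $b$ if its positions are outside $Z(b)$ and it is not free from $b$, while all its proper subfamilies are. A critical family has at most $r$ members, by quantifier elimination. Choose $b$ and a family $F$ critical for $b$ so that $n=|F|$ is maximal. We assume $n\ge2$ and derive a contradiction.

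By sliding over $b$ and applying Lemma \ref{lem:base}, we find images $F^1,F^2,\dots$ of $F$, with disjoint sets of positions, such that every proper subfamily of $F^j$ is free from $bF^{<j}$. Each $F^j$ is critical for $b$. Let $F^j_{-i}$ be $F^j$ without its $i$-th member. For fixed $i$, any finite union of the $F^j_{-i}$ is compatible, by Lemma \ref{lem:basic}(3).

For a finite set $J$ of indices, put $F^J=\bigcup_{j\in J}F^j$. Call $j$ \emph{bad for} $J$ if some proper subfamily of $F^j$ is not free from $F^J$. By Lemma \ref{lem:basic}(4), the number of such $j$ is bounded in terms of $|J|$. Fix a large $N$. Among the $N$-element subsets $J$ of $\{1,\dots,R\}$, only $O(R^{N-1})$ contain some $j$ that is bad for $J\setminus\{j\}$. Taking $R$ large, we get a set $J$ of size $N$ with no such $j$.

No $F^j$ is free from $b$, so $F^J$ is not compatible, by Lemma \ref{lem:basic}(4). Let $H\subseteq F^J$ be a minimal incompatible subfamily. If $H\cap F^j$ were a non-empty proper subfamily of $F^j$, it would be free from the compatible family $H\setminus F^j$, and $H$ would be compatible. So $H$ is a union of some of the $F^j$, necessarily at least two. For $h\in H$, the family $H\setminus\{h\}$ is then critical for $h$, and has at least $2n-1>n$ members. This contradicts the choice of $n$.
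\end{proof}

\subsection{Definability}

Compatible families $E^1,\dots,E^N$ form a \emph{test} for $b$ if the following holds: a filler whose position is outside $Z(b)$ is free from $b$ if and only if it is compatible with some $E^i$. The image of a test for $b$ under a slide over $b$ is again a test for $b$.

\begin{lemma}\label{lem:test}
Every tuple $b$ has a test whose positions lie outside $Z(b)$.
\end{lemma}
\begin{proof}
Let $E$ be a maximal compatible family of fillers that meet $b$. Let $F$ be a maximal compatible family of fillers that are free from $b$, have positions different from those of $E$, and are not compatible with $E$. Both exist by Lemma \ref{lem:basic}(4). The family $F$ is free from $b$ by Proposition \ref{prop:trivial}.

Using slides over $b$ and Lemma \ref{lem:basic}(1), choose images $(E^i,F^i)_{i\le N}$ of $(E,F)$, with disjoint sets of positions, such that $F^i$ is free from $bF^{<i}$. Then $\bigcup_iF^i$ is compatible.

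Let $g$ be a filler with position outside $Z(b)$. If $g$ is compatible with some $E^i$, then it is free from $b$, by maximality of $E^i$. Conversely, suppose that $g$ is free from $b$. If $N$ was chosen large enough, Lemma \ref{lem:basic}(4) gives $i$ such that $g$ is compatible with $F^i$ and its position is not a position of $E^i$. By maximality of $F^i$, the filler $g$ is compatible with $E^i$.
\end{proof}

\begin{prop}\label{prop:def}
Let $t\notin Z(b)\cup\I$. There is a formula $\phi(y,x)$ over $I$ such that, for every $c\equiv_I b$ and every filler $g$ at $t$, the filler $g$ is free from $c$ if and only if $\phi(g,c)$ holds.
\end{prop}
\begin{proof}
Put $Z=Z(b)\cup\{t\}$. Let $D\subset I$ be finite, containing the terms with index in $Z$ and a large number of terms from each component of $\R\setminus Z$. The limit type at $t$ over $Db$ is isolated. So it suffices to show that a filler $g$ at $t$ which realizes it is free from $b$.

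The size of $Z(bg)$ is bounded. Hence each component of $\R\setminus Z$ contains an open interval that misses $Z(bg)$ and contains $r$ indices of $D$. Let $S_0$ be the union of these intervals, one for each component. Put $S=S_0\cup Z$, and let $J$ be the part of $I$ indexed in $S$. Any $r$ terms of $J$ have the same type over $bg$ as terms of $D$ with the same order type over $Z$. Therefore $g$ realizes the limit type over $Jb$.

Take a test $\bar E=(E^i)$ for $b$ and a test $\bar H=(H^j)$ for $g$. By sliding them over $b$ and over $g$ respectively, we may assume that all their positions lie in $S_0$, and that $Z(b\bar E)$ and $Z(g\bar H)$ are contained in $S$. Choose an increasing bijection $\alpha\colon\R\to S$ that maps $\I$ onto $\I\cap S$ and fixes $Z$, these positions and these breaks. Regard $J$ as the line $(a_{\alpha(i)})_{i\in\I}$. The map $a_i\mapsto a_{\alpha(i)}$ is elementary over $b\bar E$, and also over $g\bar H$. So $\bar E$ and $\bar H$ are still tests with respect to $J$.

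With respect to $J$, the filler $g$ is free from $b$, hence compatible with some $E^i$. Let $e\in E^i$. With respect to $J$, the filler $e$ is free from $g$, hence compatible with some $H^j$.

We show that $\{e\}\cup H^j$ is compatible with respect to $I$ as well. Let $K$ be a finite tuple of terms of $I\setminus J$. With respect to $J$, the set $Z$ controls $K$. Each member of $\{e\}\cup H^j$ is free from $K$, because it is a filler of $I$ with position in $S_0$. By Proposition \ref{prop:trivial} applied to $J$, the whole family is free from $K$. Thus it realizes the limit type over $JK$. As $K$ is arbitrary, it can be inserted in $I$.

Now return to $I$. Since $\bar H$ is a test, $e$ is free from $g$. This holds for every $e\in E^i$, so $g$ is compatible with $E^i$ by Proposition \ref{prop:trivial}. Since $\bar E$ is a test, $g$ is free from $b$.
\end{proof}

\section{Dependence is algebraic}\label{sec:alg}

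\begin{thm}\label{th:alg}
Let $I$ be a line and let $f$ be a filler that meets a tuple $b$. Then $\acl(If)\cap\acl(Ib)\ne\acl(I)$.
\end{thm}
\begin{proof}
Suppose that $f$ meets $b$ and $f\ind I b$. Among all such triples $(I,b,f)$, with given lengths for $b$ and for the terms of $I$, choose one with $|Z(b)|$ maximal. Let $t_0$ be the position of $f$, and let $W$ be the component of $\R\setminus Z(b)$ containing $t_0$. Let $X$ be the set of realizations of $\tp(b/I)$. We will construct arbitrarily many compatible fillers, none of which is free from $f$.

\claim{1} Let $c\in X$ and let $g$ meet $c$. Let $h$ be a filler compatible with $g$, whose position is outside $Z(cg)$, and such that $h\ind{Ig}c$. Then $h$ is free from $c$.

\pf By Lemma \ref{lem:basic}(2), $c$ has more breaks in $Ig$ than in $I$. Those breaks lie in $Z(cg)$ or at the position of $g$, so the position of $h$ is not one of them. By maximality, $h$ is free from $c$ with respect to $Ig$, and hence with respect to $I$.

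\medskip
For $c\in X$, a \emph{copy for $c$} is an image of $f$ under an automorphism over $I$ taking $b$ to $c$, followed by a slide over $c$. Every copy $h$ for $c$ meets $c$ and satisfies $h\ind I c$. Any two copies for $c$ are related by a slide over $c$, and there are copies at every point of $W\setminus\I$.

A \emph{request for $c$} is a pair $(G,d)$, where $d$ is a tuple and $G$ is a finite set of fillers, each free from $c$. An \emph{answer} is a copy $h$ for $c$, with position outside $Z(dG)$, such that
\[
h\text{ is compatible with }g\quad\text{and}\quad h\ind{Ig}d\qquad\text{for every }g\in G.
\]
Finitely many requests can be merged into one, whose answers answer each of them.

\claim{2} Every request $(G,d)$ for $c$ has an answer at all but finitely many points of $W\setminus\I$.

\pf Let $t\in W\setminus\I$ be outside $Z(dG)$ and different from the positions of $G$. Take a copy $h$ at $t$. By sliding, we may assume that no position of $G$ is in $Z(ch)$. We look for an answer $h'\equiv_{Ic}h$. It must be compatible with each $g\in G$, and satisfy $u\notin\acl(Igh')$ for each $g\in G$ and each $u\in\acl(Igd)\setminus\acl(Ig)$. These conditions are type-definable in $h'$. So it suffices to deal with finitely many pairs $(g,u)$, say $k$ of them.

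By Fact \ref{fact:alg}(3), choose realizations $h_0,\dots,h_k$ of $\tp(h/Ic)$ with $h_i\ind I h_j$ for $i\ne j$. Apply a slide over $c$, with $\alpha$ fixing $Z(ch)\cup\{t\}$, so that no position of $G$ is in $Z(c\bar h)$. This does not change the type of any $h_i$ over $Ic$. By Lemma \ref{lem:base}, after moving $\bar h$ by an automorphism over $Ic$, every $g\in G$ is free from $c\bar h$.

Now each $h_i$ is compatible with each $g$. By Lemma \ref{lem:basic}(5), we have $h_i\ind{Ig}h_j$ for $i\ne j$. Thus each of the $k$ pairs $(g,u)$ rules out at most one $h_i$, and some $h_i$ remains.

\claim{3} Let $h$ be a copy for $c$. Every request for $c$ has an answer that lies to the right of $h$ and is not compatible with $h$.

\pf Otherwise there is a request all of whose answers to the right of $h$ are compatible with $h$. By sliding, every copy for $c$ has such a request attached to it. Using Claim 2, choose copies $h_1,h_2,\dots$ with increasing positions, each answering the requests attached to the earlier ones. They are pairwise compatible, so any finite number of them are compatible by Proposition \ref{prop:trivial}. They all meet $c$, which contradicts Lemma \ref{lem:basic}(4).

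\medskip
For $c\in X$, let $Y(c)$ be the set of fillers at $t_0$ that meet $c$.

\claim{4} If $c,c'\in X$ and $c\ind I c'$, then $Y(c)\ne Y(c')$.

\pf Suppose that $Y(c)=Y(c')$. Let $\phi$ be given by Proposition \ref{prop:def} for $t_0$. By compactness there is a formula $\theta(y)$ over $I$, true of all fillers at $t_0$, on which $\phi(y,c)$ and $\phi(y,c')$ agree. The canonical parameter of $\theta(y)\wedge\phi(y,c)$ lies in $\acl(Ic)\cap\acl(Ic')=\acl(I)$. So $Y$ takes only finitely many values on $X$, say $Y(c_1),\dots,Y(c_k)$.

Every filler at $t_0$ is conjugate to $f$ over $I$, and therefore belongs to one of these sets. But let $g$ realize an accumulation point of the types $\tp(a_i/Ic_1\dots c_k)$ as $i\to t_0$. Then $g$ is a filler at $t_0$ that is free from each of $c_1,\dots,c_k$. This is a contradiction.

\medskip
Let $N$ be large. By Fact \ref{fact:alg}(3), choose realizations $c^1,\dots,c^N$ of $\tp(b/If)$ with $c^j\ind I c^l$ for $j\ne l$. Note that $f$ is a copy for each of them. By Claim 4 the sets $Y(c^j)$ are distinct, so we can number them in such a way that $Y(c^l)\not\subseteq Y(c^j)$ for $j<l$. Pick $g_{jl}\in Y(c^l)\setminus Y(c^j)$. Thus $g_{jl}$ meets $c^l$ and is free from $c^j$.

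We choose $h_1,\dots,h_N$ in turn. The filler $h_j$ will be a copy for $c^j$ that lies to the right of $f$, is not compatible with $f$, and answers $(G_j,d)$, where
\[
G_j=\{h_i:i<j\}\cup\{g_{jl}:l>j\},\qquad d=c^1\dots c^N.
\]
Claim 3 provides $h_j$, once we know that $(G_j,d)$ is a request for $c^j$. So let $i<j$. As $h_i$ answers $(G_i,d)$, it is compatible with $g_{ij}$, its position is outside $Z(c^jg_{ij})$, and $h_i\ind{Ig_{ij}}c^j$. Since $g_{ij}$ meets $c^j$, Claim 1 shows that $h_i$ is free from $c^j$, as required.

The $h_j$ are pairwise compatible, hence compatible. None of them is free from $f$. For large $N$, this contradicts Lemma \ref{lem:basic}(4).
\end{proof}

\section{Types over finite sets}\label{sec:types}

In the following theorem, the structure $B$ is not assumed to embed in $M$.

\begin{thm}\label{th:types}
For each $n$, there are $k$ and a finite set of sorts $\Sigma$ such that the following holds. Let $B=A\cup b$ be a finite $L$-structure, where $|b|=n$ and $A$ is a substructure of $\U$. Assume that all substructures of $B$ of size at most $k$ embed in $M$. Then there is $D\subseteq A$, with $|D|+n\le k$, such that any tuple $b'$ from $\U$ which has the quantifier-free type of $b$ over $D$ and satisfies
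\[
\acl_\Sigma(Db')\cap\acl(A)\subseteq\acl(D)
\]
has the quantifier-free type of $b$ over $A$.
\end{thm}
\begin{proof}
Enumerate the sorts of $M^{eq}$, and let $\Sigma_k$ consist of the first $k$. Suppose that for each $k\ge n$ there is a counterexample $B_k=A_k\cup b$ for $k$ and $\Sigma_k$. Add a predicate for $A_k$ and constants for $b$. Let $B'=A'\cup b$ be a non-principal ultraproduct of the $B_k$. It is $\aleph_1$-saturated. Let $A\cup b$ be a countable elementary substructure of it.

All finite substructures of $B'$ embed in $M$, so we may assume that $B'\subset\U$. We replace every formula of $T$ by a quantifier-free equivalent, so that it can also be evaluated in the $B_k$. Put $m=r-1$ and $C=\acl(A'b)$.

\claim{1} Let $c$ be an $m$-tuple such that $\tp(c/C)$ is finitely satisfiable in $A$. If $b'\equiv_{A'}b$ and $b'\ind{A'}c$, then $b'c\equiv bc$.

\pf Extend $\tp(c/C)$ to a global type $q$ finitely satisfiable in $A$. By saturation, $A'$ contains a Morley sequence $I_1$ of $q$ over $Ab$, indexed by the negative rationals. Let $I_2$ be a Morley sequence of $q$ over $Cb'c$, indexed by the positive rationals. Then $I=I_1+I_2$ is a line, and $c$ is a filler at $0$.

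Since $b'\equiv_{A'}b$ and $q$ is $A$-invariant, $I$ is a Morley sequence of $q$ over $Ab'$. So $b'$ has no breaks. If $c$ is free from $b'$, then $c$ realizes $q|b'$. As $c$ also realizes $q|b$, we get $b'c\equiv bc$.

Suppose instead that $c$ meets $b'$. By Theorem \ref{th:alg}, there are tuples $d$ from $I_1$ and $e$ from $I_2$, and an imaginary $u\notin\acl(I)$ in $\acl(dec)\cap\acl(deb')$. Let $c'$ be a term of $I_2$ that precedes $e$. Then $u\notin\acl(dec')$. The type $\tp(e/db'cc')$ is isolated and finitely satisfiable in $A$. So there are $e'$ in $A$ and $u'$ with $e'u'\equiv_{db'cc'}eu$. Now
\[
u'\in\acl(A'c)\cap\acl(A'b')=\acl(A'),\qquad u'\in\acl(de'c)\setminus\acl(de'c').
\]
This is impossible, because $c$ and $c'$ both realize $q|\acl(A')$.

\medskip
Consider the pairs $(d,U)$ of the following kind: $d$ is a tuple from $A'$, and $U(x,z)$ is a $0$-definable family of finite sets of imaginaries, from finitely many sorts, such that $U(b,d)\cap\acl(A')=\emptyset$. For such a pair, let $\chi(z,y,x)$ be the formula
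\[
\forall x'\,\bigl(x'z\equiv xz\ \wedge\ U(x',z)\cap\acl(zy)=\emptyset\ \rightarrow\ x'y\equiv xy\bigr).
\]

\claim{2} For some pair $(d,U)$, the formula $\chi(d,c,b)$ holds for all $c\in A^m$.

\pf Suppose not. Two pairs can be merged by concatenating the tuples and taking the union of the sets. So by compactness there are $b'$ and $c$ such that $\tp(c/C)$ is finitely satisfiable in $A$, $b'c\not\equiv bc$, and for every pair $(d,U)$,
\[
b'\equiv_d b\quad\text{and}\quad U(b',d)\cap\acl(dc)=\emptyset.
\]
In particular $b'\equiv_{A'}b$. Let $u\in\acl(A'b')\setminus\acl(A')$. The set of conjugates of $u$ over $A'b'$ misses $\acl(A')$. For every large enough $d$, it is of the form $U(b',d)$ for a pair $(d,U)$. Hence $u\notin\acl(A'c)$. So $b'\ind{A'}c$, contradicting Claim 1.

\medskip
Fix $(d,U)$ as in Claim 2. By NIP there is $Q$ such that, in $M$, no $Q$ instances $\chi(z,c,b'')$ define Boolean independent sets. Let $N$ be given by Fact \ref{fact:pq} for $Q$. In the language with the predicate and the constants, let $\rho(z)$ say that $z$ lies in the predicate and that $U(b,z)\cap\acl(w)=\emptyset$ for every tuple $w$ of length $N|z|$ from the predicate. Then $\rho(d)$ holds in $B'$.

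By Claim 2 and elementarity, $A\cup b$ satisfies the following sentence: for all $m$-tuples $c_1,\dots,c_Q$ from the predicate, there is $z$ with $\rho(z)\wedge\bigwedge_i\chi(z,c_i,b)$. So this sentence holds in $B_k$ for arbitrarily large $k$. Fix such a $k$, large enough for all that follows.

In $B_k$, consider the sets defined by $\rho(z)\wedge\chi(z,c,b)$, for $c\in A_k^m$. No $Q$ of them are Boolean independent, since this would be witnessed in a substructure of bounded size, which embeds in $M$. Any $Q$ of them intersect. By Fact \ref{fact:pq}, there are $d_1,\dots,d_N$ satisfying $\rho$ such that, for each $c\in A_k^m$, some $\chi(d_i,c,b)$ holds. Let $D$ be the set of entries of $d_1,\dots,d_N$.

Let $b'$ have the quantifier-free type of $b$ over $D$, and suppose that $\acl_{\Sigma_k}(Db')\cap\acl(A_k)\subseteq\acl(D)$. Each $U(b',d_i)$ is contained in $\acl_{\Sigma_k}(Db')$, and misses $\acl(D)$ because $\rho(d_i)$ holds. So it misses $\acl(A_k)$.

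Given $c\in A_k^m$, choose $i$ with $\chi(d_i,c,b)$. Embed $d_icb$ in $\U$ over $d_ic$, and let $b''$ be the image of $b$. Then $b'd_i\equiv b''d_i$, so $\chi(d_i,c,b'')$ gives $b'c\equiv b''c$. As $m=r-1$ and $c$ is arbitrary, $b'$ has the quantifier-free type of $b$ over $A_k$. Thus $B_k$ is not a counterexample.
\end{proof}

The following corollary contains Theorem \ref{th:list}(1). The set $A$ must be real, while $u$ may be imaginary.

\begin{cor}\label{cor:types}
For each sort $X$ of $M^{eq}$, there are $k$, $k'$ and a finite set of sorts $\Sigma$ containing $X$ such that the following hold for all finite $A\subset\U$ and $u\in X$.
\begin{enumerate}
\item There is $D\subseteq A$ with $|D|\le k$ and $u\ind D A$, such that
\[
u'\equiv_Du\quad\text{and}\quad\acl_\Sigma(Du')\cap\acl(A)\subseteq\acl(D)\quad\Longrightarrow\quad u'\equiv_Au.
\]
This implication remains true if $D$ is enlarged inside $A$.
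\item If $u\in\acl(A)$, then $u$ is algebraic over a subset of $A$ of size at most $k$.
\item The type $\tp(u/A)$ is implied by its restrictions to the subsets of $A$ of size at most $k'$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $b$ be a tuple representing $u$, and let $D$ be given by Theorem \ref{th:types}. For $u'$ as in point 1, choose $b'$ with $b'u'\equiv_Dbu$ and $b'\ind{Du'}A$. Then $\acl(Db')\cap\acl(A)\subseteq\acl(Du')$. So $b'\equiv_Ab$, and hence $u'\equiv_Au$. Applying this to some $u'\ind D A$ shows that $u\ind D A$, which also gives point 2.

If $D\subseteq D'\subseteq A$ and $u'\equiv_{D'}u$, then $u'\ind D D'$. So the hypothesis of the implication for $D'$ implies the one for $D$.

For point 3, let $k''$ be a bound as in point 2 for all the sorts of $\Sigma$, and put $k'=k+k''$. Suppose that $u'$ agrees with $u$ over all subsets of $A$ of size at most $k'$. Any $v\in\acl_\Sigma(Du')\cap\acl(A)$ is algebraic over some $A_1\subseteq A$ of size at most $k''$. Since $u'\equiv_{DA_1}u$, we have $u'\ind D A_1$, so $v\in\acl(D)$. Now apply point 1.
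\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Finite bounds}

\begin{proof}[Proof of Theorem \ref{th:bounded}]
Take $k$ from Theorem \ref{th:types} for $n=1$. Let $B$ be a finite structure all of whose substructures of size at most $k$ embed in $M$. Write $B=A\cup\{b\}$. By induction on $|B|$, we may assume that $A\subset M$. Let $D$ be given by the theorem.

The structure $Db$ embeds in $M$, and by homogeneity it does so over $D$. By Fact \ref{fact:alg}(2), we can choose the image $b'$ of $b$ so that $b'\ind D A$. Then $Ab'$ is isomorphic to $B$, so $B$ embeds in $M$.

It follows that $M$ is determined by $L$, by $k$, and by its substructures of size at most $k$. There are countably many possibilities for these data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:finite}]
View ages as points of the compact space of all sets of isomorphism types of finite $L$-structures. The ages of the members of $\mathcal H(L,d)$ form a closed subset. Indeed, heredity and the bound on shattering are closed conditions. So are joint embedding and amalgamation, because an amalgam may be taken to be the union of the two given structures.

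An infinite member $M$ of $\mathcal H(L,d)$ is NIP, by quantifier elimination and Shelah's reduction to one variable. So every member $M$, finite or not, is finitely bounded, with some bound $k$. The members with the same substructures of size at most $k$ as $M$ form an open neighbourhood of $M$, and they all embed in $M$. Finitely many of these neighbourhoods cover $\mathcal H(L,d)$.
\end{proof}

\subsection{Quasi-finite axiomatizability}

\begin{proof}[Proof of Theorem \ref{th:list}(2)]
Take $k$ and $\Sigma$ from Theorem \ref{th:types} for $n=1$. Up to conjugation, there are finitely many pairs $(D,b)$, where $D$ is a tuple of length at most $k$ and $b$ is an element. For each of them, choose a chain
\[
\acl_\Sigma(D)=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_l=\acl_\Sigma(Db),
\]
where $V_{i+1}$ is minimal among the sets $\acl_\Sigma(DV_iv)$ with $v\in V_l\setminus V_i$. Enumerate each $V_i$. Extend $Db$ to a tuple $p$ over which all elements of $V_l$ are definable, and let $P$ be the set of realizations of $\tp(p)$.

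For $x\in P$, write $D(x)$, $b(x)$ and $V_i(x)$ for the corresponding tuples. Let $x\,E_i\,x'$ mean that $D(x)=D(x')$ and $V_i(x)=V_i(x')$ as tuples. The $E_i$-class of $p$ is its orbit over $DV_i$. It contains infinitely many $E_{i+1}$-classes, because $V_{i+1}\not\subseteq\acl(DV_i)$.

Write all these relations without quantifiers, and take the following axioms, which are true in $M$:
\begin{itemize}
\item[(i)] every substructure of size at most $k$ embeds in $M$;
\item[(ii)] for each pair $(D,b)$, every realization of $\tp(D)$ is $D(x)$ for some $x\in P$;
\item[(iii)] for each pair $(D,b)$ and each $i<l$, the scheme of infinity for $E_{i+1}\subseteq E_i$.
\end{itemize}

Let $N$ be a countable model of these axioms. By (i) and the proof of Theorem \ref{th:bounded}, we may assume that $N\subseteq M$. It suffices to show that $N$ realizes $\tp(b/A)$ for every finite $A\subset N$ and every $b\in M$. Let $D\subseteq A$ be given by Theorem \ref{th:types}. We find tuples $x_0,\dots,x_l\in P$ from $N$ such that $D(x_i)=D$ and $V_i(x_i)\cap\acl(A)\subseteq\acl(D)$.

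Axiom (ii) gives $x_0$. Suppose that we have $x_i$, and let $x\,E_i\,x_i$. If an element $v$ lies in $V_{i+1}(x)\setminus V_i(x)$, then by minimality $V_{i+1}(x)$ enumerates $\acl_\Sigma(DV_i(x_i)v)$. So each $v$ in the finite set $\acl_\Sigma(A)$ occurs in this way for only finitely many $E_{i+1}$-classes. By (iii), we can take $x_{i+1}\,E_i\,x_i$ from $N$ outside all those classes.

Finally, $b(x_l)\equiv_Db$ and $\acl_\Sigma(Db(x_l))=V_l(x_l)$. By Theorem \ref{th:types}, $b(x_l)$ realizes $\tp(b/A)$.
\end{proof}

\subsection{Strongly minimal sets}

In view of Fact \ref{fact:distal}, the two propositions below prove Theorem \ref{th:list}(3).

\begin{lemma}\label{lem:set}
If $M$ is not distal, then there are an indiscernible sequence $(c_i)_{i<\omega}$ and a $0$-definable map $\pi$ to an imaginary sort such that the $\pi(c_i)$ are distinct and form an indiscernible set.
\end{lemma}
\begin{proof}
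There is a line $I$ with two incompatible fillers $f$ and $g$, at distinct positions $s$ and $t$. By Theorem \ref{th:alg}, there are a finite set $C$ of terms and an imaginary $u\notin\acl(I)$ in $\acl(Cf)\cap\acl(Cg)$. Let $X$ be the sort of $u$, and let $Z$ be the set of indices of $C$.

By Ramsey's theorem and compactness, extend each $a_i$ with $i\notin Z$ to a tuple $\hat a_i$ such that $\acl(Ca_i)\cap X\subseteq\dcl(\hat a_i)$, and such that types over $C$ of tuples from $\hat I=(\hat a_i)$ depend only on order types over $Z$. The breaks of a finite tuple from $\hat I$ are all indices. So by Lemma \ref{lem:base} and compactness, after moving $fgu$ over $I$, each of $f$ and $g$ realizes its limit type over $C\hat I$.

We can therefore extend $f$ to a tuple $\hat f$ that realizes the limit of the types $\tp(\hat a_i/C\hat I)$ as $i\to s$. Then $u=\pi(\hat f)$ for some $0$-definable $\pi$. Let $O$ be an open interval around $s$ missing $Z\cup\{t\}$, and put $u_i=\pi(\hat a_i)$ for $i\in O\cap\I$.

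The sequence $(u_i)$ remains indiscernible when $u$ is inserted at $s$. It is not constant, because $u_i\in\acl(Ca_i)$ and $u\notin\acl(I)$. Moreover, $(\hat a_i)_{i\in O\cap\I}$ is indiscernible over $Cg$, hence over $u\in\acl(Cg)$. So $u$ can be inserted anywhere in $(u_i)$, and this sequence is an indiscernible set.
\end{proof}

\begin{prop}
If $M$ is not distal, then some strongly minimal set is definable in $M^{eq}$.
\end{prop}
\begin{proof}
Take $(c_i)$ and $u_i=\pi(c_i)$ as in Lemma \ref{lem:set}, and let $q$ be the global average type of the $u_i$. By NIP, every instance of a given formula agrees with $q$ on all but a bounded number of the $u_i$. By Corollary \ref{cor:types}(3), $q$ is determined by its restriction to finitely many formulas. Each of these is decided by a majority vote among $u_0,\dots,u_N$, for a suitable $N$. So $q$ is invariant over $C=c_0\dots c_N$, and $(u_i)_{i>N}$ is a Morley sequence of $q$ over $C$.

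Let $A_n=Cc_{N+1}\dots c_{N+n}$ and let $u$ realize $q|A_n$. Corollary \ref{cor:types}(1) gives a set $D$ with $C\subseteq D\subseteq A_n$, of size bounded independently of $n$. Choose $v\in\acl_\Sigma(Du)\setminus\acl(D)$ with $\acl_\Sigma(Dv)$ minimal. Let $S$ be the infinite set of realizations of $\tp(v/D)$. Say that $u'$ \emph{lifts} $v'\in S$ if $u'v'\equiv_Duv$.

If $v'\in S\setminus\acl(A_n)$, then $\acl_\Sigma(Dv')\cap\acl(A_n)\subseteq\acl(D)$ by minimality. So a lift $u'$ with $u'\ind{Dv'}A_n$ realizes $q|A_n$. Thus $A=A_n$ satisfies:
\[
(*)\qquad\text{every element of }S\setminus\acl(A)\text{ has a lift that realizes }q|A.
\]

There are finitely many possibilities for $\tp(Duv/C)$. So we can fix $D$, $u$ and $v$ such that, for arbitrarily large $n$, some conjugate $A\supseteq D$ of $A_n$ over $C$ satisfies $(*)$. For $n$ large, $\dcl(A)$ contains a Morley sequence of $q$ over $D$ of any prescribed finite length: choose its terms one by one, each time avoiding a bounded number of conjugates of the $u_i$. All Morley sequences of that length are conjugate over $D$. Hence each of them lies in $\dcl(A)$ for some finite $A\supseteq D$ satisfying $(*)$.

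\medskip\noindent\underline{Claim}: If $v_1,\dots,v_j\in S$ and $v_i\notin\acl(Dv_{<i})$ for each $i$, then the $v_i$ have lifts that form a Morley sequence of $q$ over $D$.

\pf By induction, $v_{<j}$ lifts to a Morley sequence $u'_{<j}$. Take $A$ satisfying $(*)$ with $u'_{<j}$ in $\dcl(A)$. The claim depends only on $\tp(v_1\dots v_j/D)$, so we may move $v_j$ over $Dv_{<j}$ and assume that $v_j\notin\acl(A)$. Now apply $(*)$.

\medskip
Let $E\supseteq D$ be finite. Suppose that infinitely many elements of $S$ have no lift realizing $q|E$. Among them we can choose an arbitrarily long sequence as in the claim. It lifts to a Morley sequence no term of which realizes $q|E$. This is impossible, since only boundedly many terms can fail to realize $q|E$.

A realization of $q|E$ lifts at most $\ell$ elements, where $\ell$ is the number of conjugates of $v$ over $Du$. All realizations of $q|E$ are conjugate over $E$. So $S$ contains at most $\ell$ non-algebraic types over $E$, whatever $E$ is. Therefore $S$ cannot be split into more than $\ell$ infinite definable sets. Any piece of a splitting into the maximal number of such sets is strongly minimal.
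\end{proof}

\begin{prop}
If a strongly minimal set $S$ is definable in $M^{eq}$, then $T$ is not finitely axiomatizable.
\end{prop}
\begin{proof}
Let $S$ be defined over a finite $C\subset M$, and fix $n$. We construct $N\subseteq M$ that contains $C$, satisfies $\varepsilon_n$, and is such that $\acl(N)\cap S$ is finite. Such an $N$ is not an elementary substructure, so by quantifier elimination it is not a model of $T$. As $n$ is arbitrary, the result then follows by compactness.

Let $B$ be finite, and let $\tau$ be a 1-type over at most $n$ elements of $B$. Regard the extensions of $\tau$ to $B$ as sets of atomic formulas. They form a family whose VC-dimension is bounded independently of $B$. By Fact \ref{fact:cct}, one of them is implied by its restriction to at most $k_1$ elements of $B$, where $k_1$ depends only on $n$. Call such types \emph{$k_1$-isolated}.

Let $k$ be given by Corollary \ref{cor:types}(2) for the sort of $S$. Let $m$ be larger than $|\acl(E)\cap S|$ for every $E$ of size at most $|C|+k_1+k+1$.

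\medskip\noindent\underline{Claim}: Let $B\supseteq C$ be finite, with $|\dcl(B)\cap S|\ge m$. If $\tp(c/B)$ is $k_1$-isolated, then $\acl(Bc)\cap S=\acl(B)\cap S$.

\pf Suppose that $u\in S$ lies in $\acl(Bc)\setminus\acl(B)$. Choose $B_1$ with $C\subseteq B_1\subseteq B$ and $|B_1|\le|C|+k_1+k$, such that $\tp(c/B_1)$ implies $\tp(c/B)$ and $u\in\acl(B_1c)$. Choose $u'\in\dcl(B)\cap S$ outside $\acl(B_1c)$.

By strong minimality $u\equiv_{B_1}u'$, so there is $c'$ with $c'u'\equiv_{B_1}cu$. Then $u'\in\acl(B_1c')$ and $c'\equiv_Bc$. Since $u'\in\dcl(B)$, we get $u'\in\acl(B_1c)$, a contradiction.

\medskip
Start with any $B$ as in the claim. Add elements one at a time, each with a $k_1$-isolated type over the current set, so that every 1-type over at most $n$ elements of the union is eventually realized. The union $N$ satisfies $\varepsilon_n$, and by the claim $\acl(N)\cap S=\acl(B)\cap S$ is finite.
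\end{proof}

\section{The rest of the conjecture}\label{sec:open}

Two parts of \cite[Conjecture 8.1]{Rank1} are not settled here. Part (1) predicts that the automorphism group of $M$ acts oligomorphically on $S_1(M)$. Part (2) predicts that $M$ is interpretable in a distal finitely homogeneous structure. For part (2), Theorem \ref{th:list}(3) identifies the obstacle: an expansion that still satisfies $(\star)$ is distal exactly when it has no strongly minimal set left. We do not know whether all such sets can be removed while keeping NIP and finite homogeneity.

Our proof of Theorem \ref{th:bounded} uses compactness and gives no value for the bound $k$. It would be interesting to estimate $k$ in terms of $L$, the VC-dimension, and the sizes of the finite sets occurring in definable families in $M^{eq}$.

\end{document}
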